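\documentclass[12pt]{article}
\usepackage[margin=30mm]{geometry}
\usepackage{amsthm,amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathcal A}
\newcommand{\C}{\mathcal C}
\newcommand{\T}{\mathcal T}
\newcommand{\EL}{\mathcal{EL}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\St}{\mathrm{St}}

\begin{document}

\noindent{\Large\bfseries Punctures, associahedra, and ending laminations}

\bigskip
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\noindent{\em Abstract.}
Collapsing suitable subgraphs of the flip-graph of a surface produces two hyperbolic graphs, the arc graph and the curve graph. We study the topological dimension of their boundaries. The boundary of the curve graph is the space of ending laminations. We show that it has dimension exactly $3g+p-4$ when the genus $g$ is at most $3$, whatever the number $p$ of punctures, and dimension at most $4g+p-7$ when $g\geq3$. In particular, the value predicted by duality with the curve complex is wrong for every surface of genus at least $3$ and every punctured surface of genus $2$. We also compute the dimension of the boundary of the arc graph in genus at most $2$. The proofs rely on the trees swept out by a puncture and on a mirror symmetry of an associahedron inside the curve complex.

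\section{Introduction}

Two triangulations of a surface are adjacent in its \emph{flip-graph} when they have all their arcs but one in common. For a polygon, one obtains the graph of the associahedron. Parlier and Pournin \cite{PP} examined what becomes of this graph when a puncture is added, paying particular attention to the subgraphs formed by the triangulations through a given arc. For most surfaces, these subgraphs are still strongly convex, but the flip-graph is infinite and quasi-isometric to the mapping class group \cite{DP}. Questions about its diameter then give way to questions about its shape at infinity.

Let $S$ be the orientable surface of genus $g$ with $p$ punctures, where $3g+p\geq5$. If we cone off the above subgraphs in the flip-graph of $S$, we obtain, up to quasi-isometry, the \emph{arc graph} $\A(S)$. If we cone off the orbits of curve stabilizers instead, we obtain the \emph{curve graph} $\C(S)$, which also makes sense when $p=0$. Both graphs are Gromov hyperbolic \cite{MM,MS}. The boundary of $\C(S)$ is the space $\EL(S)$ of ending laminations \cite{Kl}, and our main concern is the covering dimension of this space.

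Hensel and Przytycki \cite{HP} identified $\EL(S)$ for the five-punctured sphere, and Gabai \cite{Ga} did so for all punctured spheres. In general, Gabai proved that
\begin{equation}\label{eq:gabai}
3g+p-4\leq\dim\EL(S)\leq
\begin{cases}
4g+p-4&\text{if }p>0,\\
4g-5&\text{if }p=0.
\end{cases}
\end{equation}
Bestvina and Bromberg \cite{BB} extended the upper bounds to the capacity dimension. There is a natural candidate for the exact value. Curves are dense in the sphere of projective measured laminations, and the curve complex is homotopy equivalent to a wedge of spheres \cite{Ha}. Alexander duality then suggests that $\EL(S)$ has dimension $v-1$, where $v$ is the virtual cohomological dimension of the mapping class group. This is the dimension in the conjectural description of $\EL(S)$ proposed at the end of \cite{Ga}. For $g\geq2$, it equals $4g+p-5$ if $p>0$ and $4g-6$ if $p=0$. Our first result says that, in low genus, the truth lies at the other end of \eqref{eq:gabai}.

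\begin{theorem}\label{thm:low}
If $g\leq3$, then $\dim\EL(S)=3g+p-4$.
\end{theorem}

The two values coincide when $g\leq1$ and for the closed surface of genus $2$. The new cases are the punctured surfaces of genus $2$ and all the surfaces of genus $3$, and in each of them the prediction fails. It fails in every higher genus as well.

\begin{theorem}\label{thm:high}
If $g\geq3$, then $\dim\EL(S)\leq4g+p-7$.
\end{theorem}

These statements restrict which hyperbolic spaces fit in the curve graph. For instance, the boundary of a convex cocompact subgroup embeds in $\EL(S)$ \cite{KL}. By \cite{BM}, such a subgroup therefore has virtual cohomological dimension at most $3g+p-3$ when $g\leq3$, and at most $4g+p-6$ when $g\geq3$. The method also applies to the arc graph.

\begin{theorem}\label{thm:arc}
Assume that $p\geq1$. If $g\leq2$, then $\dim\partial\A(S)=3g+p-4$. If $g\geq2$, then $\dim\partial\A(S)\leq4g+p-6$.
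\end{theorem}

We bound the dimension of these boundaries by the cohomology of the mapping class group, with coefficients that curve or arc stabilizers cannot detect. This step is modelled on the theorem of Bestvina and Mess for hyperbolic groups \cite{BM}. By itself it gives the bound $v-1$, which one would also expect from the $\mathcal Z$-structures of \cite{DMS2,Ham}, and which we do not claim as new.

Two further ideas bring us below $v-1$. First, a puncture moves in a hyperbolic plane, but only the tree dual to a curve in this plane matters, so the first puncture costs one dimension instead of two. These trees were studied by Kent, Leininger, and Schleimer \cite{KLS}. Second, Broaddus \cite{Br} showed that the homology of the curve complex of a closed surface is generated by the orbit of one sphere, which is dual to an associahedron. We observe that this sphere is fixed by a reflection of the surface, and we use the reflection to remove one more dimension. We do not determine $\dim\EL(S)$ when $g\geq4$, and we state a conjecture about it at the end of the article.

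\section{Preliminaries}

We first collect the known results on arcs, curves, and mapping class groups that will be needed. We then recall how dimension is read from cohomology, and introduce the invariant that the rest of the article estimates.

\subsection{Arc graphs and curve graphs}\label{sec:graphs}

Curves and arcs are simple, essential, and considered up to isotopy. Arcs end at punctures. They are the vertices of $\C(S)$ and $\A(S)$ respectively, and edges record disjointness. Throughout, $Y$ stands for one of these two graphs, with $p\geq1$ in the case of $\A(S)$. The mapping class group $\Mod(S)$ acts on $Y$ with finitely many orbits of vertices.

The boundary $\partial Y$ is metrizable and has finite covering dimension. For $\C(S)$, this is \eqref{eq:gabai}. For $\A(S)$, it holds because the asymptotic dimension of this graph is finite \cite{FS} and bounds the dimension of its boundary \cite{McS}. Moreover, $\partial\A(S)$ contains $\EL(S)$ as a subspace \cite{Ph}. Hence, in both cases,
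\begin{equation}\label{eq:lower}
3g+p-4\leq\dim\partial Y<\infty.
\end{equation}

We also need the combing of Durham, Minsky, and Sisto \cite{DMS}. It joins any two elements of $\Mod(S)$ by a discrete path with uniformly bounded steps, which we keep constant once it reaches its endpoint. These paths have two properties.
\begin{itemize}
\item[(i)] Paths with the same origin and adjacent endpoints are uniformly close at all times.
\item[(ii)] Each path projects to a uniform unparametrized quasi-geodesic in the curve graph of every subsurface.
\end{itemize}
Fix an orbit map $\Mod(S)\to Y$. Property (ii) has the following consequence.
\begin{itemize}
\item[(iii)] If the endpoints of a path have images at distance at most $R$ in $Y$, then the image of the whole path has diameter bounded in terms of $R$.
\end{itemize}
This is immediate for $\C(S)$. For $\A(S)$, it follows from the formula of Masur and Schleimer \cite{MS}, which estimates distances in $\A(S)$ by the sum of the large projections to the subsurfaces met by every arc.

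\subsection{Mapping class groups}\label{sec:groups}

Denote by $S_{g,q}$ the surface of genus $g$ with $q$ punctures. When $g\geq2$, we fix a torsion-free subgroup $\Gamma_0$ of finite index in $\Mod(S_{g,0})$ and call $\Gamma_q$ its preimage in the pure mapping class group of $S_{g,q}$. There are Birman exact sequences \cite{FM}
\[
1\to\pi_1(S_{g,q})\to\Gamma_{q+1}\to\Gamma_q\to1,
\]
and we set $\Gamma=\Gamma_p$. When $g\leq1$, we let $\Gamma$ be any torsion-free subgroup of finite index in $\Mod(S)$. In all cases, $\Gamma$ is of \emph{type F}, that is, it has a finite classifying complex.

According to Harer \cite{Ha}, $\Gamma$ has cohomological dimension $3g+p-3$ when $g\leq1$, and $\Gamma_0$ has cohomological dimension $4g-5$. Furthermore, the reduced homology of the curve complex of $S_{g,0}$ is concentrated in degree $2g-2$. If $\St$ denotes this homology group then, for every $\Gamma_0$-module $N$,
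\begin{equation}\label{eq:harer}
H^{4g-5}(\Gamma_0;N)\cong\St\otimes_{\Gamma_0}N.
\end{equation}

We will use three standard facts about a group $K$ of type F \cite{Bro}. Finite index subgroups of $K$, and extensions of $K$ by groups of type F, are of type F. The cohomology of $K$ commutes with increasing unions of modules. Finally, if $K$ has cohomological dimension $d$, then $H^d(K;N)\cong H^d(K;\Z K)\otimes_KN$.

\subsection{Dimension}\label{sec:dim}

If a metrizable space $X$ has finite covering dimension $j\geq1$, then the \v Cech cohomology group $\check H^j(X,Z;\Z)$ is non-zero for some closed subset $Z$ of $X$. This is Alexandroff's theorem (see \cite{Dy}).

We describe this group with Alexander--Spanier cochains \cite{Do,Sp}. A \emph{$j$-cochain on a set} is an alternating integer-valued function of $j+1$ of its points or, equivalently, a simplicial cochain on the full simplex spanned by this set. We write $\delta$ for the coboundary. A cochain \emph{vanishes on} a subset $U$ if it is zero on all the simplices with vertices in $U$.

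Every class in $\check H^j(X,Z;\Z)$ is represented by a cochain $\varphi$ such that $\delta\varphi$ vanishes on a neighborhood of each point of $X$, and $\varphi$ vanishes on a neighborhood of each point of $Z$. The class is zero if there is a cochain $\theta$ such that $\varphi-\delta\theta$ vanishes on a neighborhood of each point of $X$, and $\theta$ vanishes on a neighborhood of each point of $Z$.

\subsection{Acyclic modules}

Call a $\Gamma$-module $M$ \emph{$Y$-acyclic} if $H^j(K;M)=0$ for all $j>0$ and for every subgroup $K$ of $\Gamma$ that is of type F and fixes a vertex of $Y$. We denote by $k(Y)$ the least positive integer such that
\[
H^j(\Gamma;M)=0\quad\text{for all }j>k(Y)\text{ and all $Y$-acyclic modules }M.
\]
It is at most the cohomological dimension of $\Gamma$. In Sections \ref{sec:punctures} and \ref{sec:mirror} we improve on this bound, and in Section \ref{sec:boundary} we prove that $\dim\partial Y\leq k(Y)-1$.

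\section{Adding punctures}\label{sec:punctures}

In this section $g\geq2$, and $M$ is a $Y$-acyclic module. If $K$ is a subgroup of $\Gamma_q$, where $q\leq p$, then $\widehat K$ denotes its preimage in $\Gamma$. We begin by showing that, once a curve or an arc is fixed, each new puncture adds at most one degree of cohomology.

\begin{lemma}\label{lem:tree}
Let $K$ be a subgroup of $\Gamma_q$ of type F. Assume that $K$ fixes an oriented curve of $S_{g,q}$ if $Y=\C(S)$, and an oriented arc of $S_{g,q}$ if $Y=\A(S)$. Then $H^j(\widehat K;M)=0$ for all $j>p-q$.
\end{lemma}

\begin{proof}
We argue by induction on $p-q$. When $q=p$, the statement is the definition of $Y$-acyclicity. Assume that $q<p$. Give $S_{g,q}$ a hyperbolic metric of finite area, and realize the fixed curve or arc as a geodesic $\alpha$. The lifts of $\alpha$ are disjoint lines in the hyperbolic plane. Let $T$ be their dual tree, whose vertices are the complementary regions.

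Call $K'$ the preimage of $K$ in $\Gamma_{q+1}$. Its elements are the lifts to the hyperbolic plane of the elements of $K$, considered through their action on the circle at infinity. Thus $K'$ acts on $T$. It does not invert any edge, because $K$ preserves the orientation of $\alpha$.

Consider a vertex of $T$, and choose the new puncture $z$ to be the image of a point $\tilde z$ in the corresponding region. An element of $K'$ that fixes this vertex is a lift of a homeomorphism preserving $\alpha$. After an isotopy supported away from $\alpha$, this lift fixes $\tilde z$. The element therefore fixes $\alpha$, viewed as an oriented curve or arc of $S_{g,q}\setminus\{z\}$. Hence every vertex stabilizer, and so every edge stabilizer, fixes an oriented curve or arc of $S_{g,q+1}$.

These stabilizers are of type F. Indeed, $\pi_1(S_{g,q})$ has finitely many orbits of vertices and edges in $T$, with finitely generated free stabilizers. Each stabilizer in $K'$ is then an extension of a finite index subgroup of $K$ by a finitely generated free group.

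Now $\widehat K$ acts on $T$ through $K'$. By induction, its vertex and edge stabilizers have no cohomology with coefficients in $M$ above degree $p-q-1$. The result follows from the Mayer--Vietoris sequence of this action.
\end{proof}

Let $\Pi$ be the kernel of $\Gamma\to\Gamma_0$. When $p\geq1$, this surface braid group has cohomological dimension $p+1$, but its top degree is invisible to $M$.

\begin{lemma}\label{lem:braid}
For all $j>p$, $H^j(\Pi;M)=0$.
\end{lemma}

\begin{proof}
If $Y=\C(S)$, apply Lemma \ref{lem:tree} to the trivial subgroup of $\Gamma_0$.

Assume that $Y=\A(S)$. Let $\Pi'$ be the kernel of $\Gamma\to\Gamma_1$, and set $N=H^{p-1}(\Pi';M)$. By Lemma \ref{lem:tree}, $H^j(\Pi';M)=0$ when $j>p-1$. Since $\Pi/\Pi'=\pi_1(S_{g,0})$, the Hochschild--Serre spectral sequence shows that $H^j(\Pi;M)=0$ when $j>p+1$, and that
\[
H^{p+1}(\Pi;M)\cong H^2(\pi_1(S_{g,0});N).
\]
By Poincar\'e duality, the right-hand side is the group of coinvariants of $N$.

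Let $K$ be the cyclic subgroup of $\Gamma_1$ generated by pushing the puncture along an essential simple loop. This loop is an oriented arc of $S_{g,1}$ fixed by $K$. The coinvariants of $N$ under $K$ form the group $H^1(K;N)\cong H^p(\widehat K;M)$, which is zero by Lemma \ref{lem:tree}. The coinvariants under $\pi_1(S_{g,0})$ are a quotient of it, so they vanish too.
\end{proof}

As $\Gamma_0$ has cohomological dimension $4g-5$, the spectral sequence of the extension $\Pi\to\Gamma\to\Gamma_0$ gives the following.

\begin{proposition}\label{prop:punctures}
If $g\geq2$, then $k(Y)\leq4g+p-5$. Moreover, for every $Y$-acyclic module $M$,
\[
H^{4g+p-5}(\Gamma;M)\cong H^{4g-5}\big(\Gamma_0;H^p(\Pi;M)\big).
\]
\end{proposition}

\section{The associahedron and its mirror}\label{sec:mirror}

We now prove that the last group in Proposition \ref{prop:punctures} vanishes when $g\geq3$ and $Y$ is the curve graph. In view of \eqref{eq:harer}, we need generators of $\St$.

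\subsection{A sphere in the curve complex}

Consider a \emph{chain} $c_1,\ldots,c_{2g}$ of curves in $S_{g,0}$: consecutive curves cross once, and the other pairs are disjoint. Any two such chains differ by a mapping class. For a non-empty proper subset $J$ of $\{1,\ldots,2g\}$, let $\sigma_J$ be the multi-curve formed by the essential boundary components of a regular neighborhood of $\bigcup_{j\in J}c_j$. It is not empty, and nested subsets give multi-curves that do not cross.

These subsets $J$ are the vertices of the barycentric subdivision $\Sigma$ of the boundary of a $(2g-1)$-simplex. Sending $J$ to the barycenter of $\sigma_J$ defines a map from the sphere $\Sigma$ to the curve complex. Denote its homology class by $s\in\St$.

\begin{theorem}[Broaddus \cite{Br}, see also \cite{BBM}]\label{thm:broaddus}
The class $s$ generates $\St$ as a $\Mod(S_{g,0})$-module.
\end{theorem}

Broaddus describes his generator by $2g$ loops at a base point, freely homotopic to the curves of a chain. Both descriptions send a simplex of $\Sigma$ with smallest vertex $J$ into the complex of the curves that cross no $c_j$ with $j\in J$. This complex is a cone, so they give the same class up to sign. The same sphere can be triangulated using only the subsets $J$ that are intervals. These correspond to the diagonals of a $(2g+2)$-gon, and the sphere is then dual to the associahedron of this polygon.

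\subsection{Symmetric surfaces}

Let $P$ be a sphere with $g+1$ holes, with boundary curves $b_1,\ldots,b_{g+1}$. We view $S_{g,0}$ as the double of $P$, and call $r$ the reflection that exchanges its two halves. Choose disjoint arcs $a_1,\ldots,a_g$ in $P$ such that $a_i$ joins $b_i$ to $b_{i+1}$. For $1\leq i\leq g$, let $c_{2i-1}$ be $b_i$ and let $c_{2i}$ be the double of $a_i$. This is a chain whose curves are all invariant under $r$. Hence \emph{every multi-curve $\sigma_J$ is invariant under $r$.}

Doubling homeomorphisms of $P$ embeds the pure mapping class group of $S_{0,g+1}$ in $\Mod(S_{g,0})$. Call its image $H_0$. This group fixes the oriented curve $b_1$. It is an iterated extension of $g-2$ finitely generated free groups, so it is of type F and has cohomological dimension $g-2$.

Let $\T$ be the Teichm\"uller space of $S_{g,0}$. The fixed set $\T^r$ of $r$ is the Teichm\"uller space of the hyperbolic metrics on $P$ with geodesic boundary. It is homeomorphic to $\mathbb R^{3g-3}$, and $H_0$ acts freely and properly on it.

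\begin{lemma}\label{lem:mirror}
Let $H$ be a finite index subgroup of $H_0$ that preserves the orientation of $\T^r$. Then $s$ lies in the image of a homomorphism of $H$-modules
\[
H^{g-2}(H;\Z H)\to\St.
\]
\end{lemma}

\begin{proof}
For small $\varepsilon>0$, let $\T_\varepsilon$ be the open subset of $\T$ where some curve has length less than $\varepsilon$. It is covered by the sets where a given curve has length less than $\varepsilon$. The nerve of this cover is the curve complex, and the non-empty intersections are contractible, because lengths are convex along Weil--Petersson geodesics \cite{Wo}. Therefore $\St\cong\widetilde H_{2g-2}(\T_\varepsilon)$, equivariantly and compatibly with changes of $\varepsilon$.

We first show that, for every $\varepsilon$, the class $s$ is represented by a cycle in $\T^r\cap\T_\varepsilon$. Let $O_J$ be the subset of $\T^r$ where all the curves of $\sigma_J$ have length less than $\varepsilon$. If $J_1\subset\cdots\subset J_l$, then $O_{J_1}\cap\cdots\cap O_{J_l}$ is not empty, since an $r$-invariant multi-curve can be pinched symmetrically. This intersection is convex, as $\T^r$ is the fixed set of an isometry, and it is therefore contractible.

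Let $D_J$ be the cell of $\Sigma$ dual to the vertex $J$. Extending over the dual cells by increasing dimension, we obtain a map $\Sigma\to\T^r\cap\T_\varepsilon$ that sends each $D_J$ into $O_J$. Its composition with the nerve map sends $D_J$ into the star of the simplex $\sigma_J$, and so does the map that defines $s$. For nested subsets, the intersection of these stars is the star of a simplex, hence contractible. The two maps are then homotopic, as required.

Now let $X_\varepsilon=\T^r\setminus\T_\varepsilon$. These sets are closed and exhaust $\T^r$. By Mumford's compactness theorem, $H$ acts cocompactly on each of them. Since $\T^r$ is a contractible manifold of dimension $3g-3$, Alexander--Poincar\'e duality gives isomorphisms of $H$-modules
\[
\widetilde H_{2g-2}(\T^r\cap\T_\varepsilon)\cong H_{2g-1}(\T^r,\T^r\setminus X_\varepsilon)\cong\check H_c^{g-2}(X_\varepsilon).
\]
When $\varepsilon'<\varepsilon$, the map induced by the inclusion of $\T_{\varepsilon'}$ in $\T_\varepsilon$ corresponds to the restriction from $X_{\varepsilon'}$ to $X_\varepsilon$. By the first part of the proof, $s$ thus lies in the image of
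\begin{equation}\label{eq:restriction}
\check H_c^{g-2}(X_{\varepsilon'})\to\check H_c^{g-2}(X_\varepsilon)\to\St
\end{equation}
for all $\varepsilon'<\varepsilon$.

Let $E_H$ be the universal cover of a finite classifying complex of $H$. There are equivariant maps $\T^r\to E_H\to\T^r$ whose composition is equivariantly homotopic to the identity. Fix $\varepsilon$. By cocompactness, both the image of $E_H$ and the tracks of the points of $X_\varepsilon$ under this homotopy lie in some $X_{\varepsilon'}$. The inclusion of $X_\varepsilon$ in $X_{\varepsilon'}$ then factors through $E_H$ up to proper equivariant homotopy. Hence the first map in \eqref{eq:restriction} factors through $H_c^{g-2}(E_H)=H^{g-2}(H;\Z H)$, which completes the proof.
\end{proof}

\begin{proposition}\label{prop:mirror}
If $g\geq3$, then $k(\C(S))\leq4g+p-6$.
\end{proposition}

\begin{proof}
Let $M$ be a $\C(S)$-acyclic module, and set $N=H^p(\Pi;M)$. By Proposition \ref{prop:punctures} and \eqref{eq:harer}, it suffices to show that $\St\otimes_{\Gamma_0}N=0$. According to Theorem \ref{thm:broaddus}, this group is generated by the elements $\gamma s\otimes x$, where $\gamma\in\Mod(S_{g,0})$ and $x\in N$.

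Fix $\gamma$, and let $H$ be a finite index subgroup of $\gamma H_0\gamma^{-1}\cap\Gamma_0$ that preserves the orientation of $\gamma\T^r$. By Lemma \ref{lem:mirror}, $\gamma s\otimes x$ lies in the image of
\[
H^{g-2}(H;\Z H)\otimes_HN\cong H^{g-2}(H;N).
\]
Since $H$ has cohomological dimension $g-2$, Lemma \ref{lem:braid} and the Hochschild--Serre spectral sequence identify this group with $H^{g-2+p}(\widehat H;M)$. Now $H$ is of type F and fixes the oriented curve $\gamma b_1$. As $g-2+p>p$, Lemma \ref{lem:tree} shows that $H^{g-2+p}(\widehat H;M)=0$. Therefore $\gamma s\otimes x=0$.
\end{proof}

\section{The boundary at infinity}\label{sec:boundary}

It remains to relate $k(Y)$ to $\partial Y$. We first turn the vanishing of cohomology into a statement about the supports of cochains on $Y$, and then push this statement to the boundary. The genus is arbitrary in this section.

\subsection{Primitives with controlled support}

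Let $E$ be the universal cover of a finite simplicial classifying complex of $\Gamma$. Choose a $\Gamma$-equivariant map $\pi$ from the vertices of $E$ to those of $Y$. It sends the simplices of $E$ to sets of uniformly bounded diameter. The \emph{trace} of a chain or a cochain on $E$ is the image under $\pi$ of the vertices of the simplices in its support.

\begin{lemma}\label{lem:control}
For every $j>k(Y)$, there is a constant $c$ such that each $j$-cocycle $z$ on $E$ is the coboundary of a cochain whose trace lies within distance $c$ of the trace of $z$.
\end{lemma}

\begin{proof}
Otherwise there are cocycles $z_1,z_2,\ldots$, with traces $A_1,A_2,\ldots$, such that $z_i$ has no primitive with trace within distance $i$ of $A_i$.

Fix a vertex $o$ of $Y$. Let $M_c$ be the group of the sequences $(f_i)$ of functions $\Gamma\to\Z$ such that $xo$ is within distance $c$ of $A_i$ whenever $f_i(x)\neq0$. Let $M$ be the union of the groups $M_c$. It does not depend on $o$, and it is a $\Gamma$-module for the action $(\gamma f_i)(x)=f_i(x\gamma)$.

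Let $K$ be a subgroup of type F that fixes a vertex of $Y$, and take $o$ to be this vertex. The condition on $x$ in the definition of $M_c$ then only depends on the coset $xK$. Hence $M_c$ is a $K$-submodule, and it is a product of copies of the module of all functions $K\to\Z$. Such a module is coinduced from the trivial group, so it has no cohomology in positive degrees. The same holds for the increasing union $M$. Thus $M$ is $Y$-acyclic, and $H^j(\Gamma;M)=0$.

We compute this group with the equivariant $M$-valued cochains on $E$. Evaluating at the identity of $\Gamma$ identifies them with the sequences $(u_i)$ of integral cochains on $E$ such that the trace of $u_i$ is within some distance $c$ of $A_i$, where $c$ does not depend on $i$. The sequence $(z_i)$ is a cocycle of this kind, hence a coboundary. For $i\geq c$, this contradicts the choice of $z_i$.
\end{proof}

\begin{lemma}\label{lem:fill}
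For all $j$ and $R$, there is $R_1$ such that every reduced $j$-cycle in $E$ whose trace has diameter at most $R$ bounds a chain whose trace has diameter at most $R_1$.
\end{lemma}

\begin{proof}
We transport the combing of Section \ref{sec:graphs} to the vertices of $E$, which is quasi-isometric to $\Mod(S)$. Pick a vertex $x_0$ of the cycle. For each vertex $x$, let $F_t(x)$ be the position at time $t$ of the path from $x_0$ to $x$. By (i), the maps $F_t$ are uniformly coarsely Lipschitz, and $F_t$ is uniformly close to $F_{t+1}$.

Since $E$ is contractible and cocompact, a cycle of bounded diameter in $E$ bounds a chain of bounded diameter. Working by increasing dimension, we can therefore extend the maps $F_t$ to chain maps, and join consecutive ones by chain homotopies. All of them send a simplex containing $x$ to a chain uniformly close to $F_t(x)$. We can arrange that $F_0$ kills reduced cycles and that, for large $t$, the map $F_t$ is the identity on the given cycle.

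The sum of the homotopies provides a filling that stays uniformly close to the paths from $x_0$ to the vertices of the cycle. By (iii), its trace has diameter bounded in terms of $j$ and $R$.
\end{proof}

We now consider cochains on the vertex set of $Y$, in the sense of Section \ref{sec:dim}. Denote by $B(x,R)$ the ball of radius $R$ around a vertex $x$ of $Y$.

\begin{lemma}\label{lem:coarse}
For every $j>k(Y)$ and every $R$, there is $R'\geq R$ with the following property. Each $j$-cocycle $z$ on $Y$ has a primitive $w$ that vanishes on $B(x,R)$ whenever $z$ vanishes on $B(x,R')$.
\end{lemma}

\begin{proof}
The map $\pi$ is simplicial from $E$ to the full simplex $\Delta$ on the vertices of $Y$. We build a chain map $f$ in the opposite direction. It sends each vertex $x$ of $Y$ to a vertex of $E$ whose image under $\pi$ is uniformly close to $x$, and it is extended by increasing dimension using Lemma \ref{lem:fill}. The trace of $f(\sigma)$ is then within a distance of $\sigma$ that only depends on the dimension and the diameter of $\sigma$.

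Any set of vertices spans an acyclic subcomplex of $\Delta$. Hence there is a chain homotopy $D$ with $\partial D+D\partial=\pi_*f-\mathrm{id}$, such that the vertices of $D(\sigma)$ satisfy a similar bound.

By Lemma \ref{lem:control}, $\pi^*z=\delta u$, where the trace of $u$ lies within distance $c$ of the trace of $\pi^*z$. Set $w=u\circ f-z\circ D$. As $z$ is a cocycle,
\[
\delta w=z\circ(\pi_*f-D\partial)=z\circ(\mathrm{id}+\partial D)=z.
\]
If $\sigma$ lies in $B(x,R)$ and $w(\sigma)\neq0$, then one of the two terms of $w(\sigma)$ is non-zero. In both cases, $z$ is non-zero on a simplex whose vertices are within a distance of $x$ that only depends on $j$ and $R$.
\end{proof}

\subsection{The dimension of the boundary}

Fix a vertex $o$ of $Y$. We write $|x|$ for the distance from $o$ to $x$, and $(\cdot|\cdot)$ for the Gromov product at $o$, extended to $\partial Y$. The sets
\[
U(\lambda,t)=\{\mu\in\partial Y:(\lambda|\mu)\geq t\}
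\]
form a basis of neighborhoods of $\lambda$ in $\partial Y$. Choose an integer $\kappa\geq1$ with the following properties.
\begin{itemize}
\item For all $x,y,z$ in $Y\cup\partial Y$, we have $(x|z)\geq\min\{(x|y),(y|z)\}-\kappa$.
\item For each $\lambda\in\partial Y$ and each integer $t\geq0$, there is a vertex $\lambda_t$ such that $|\lambda_t|=t$ and $(\lambda_t|\lambda)\geq t-\kappa$.
\item For each vertex $x$, there is a point $b(x)\in\partial Y$ such that $(x|b(x))\geq|x|-\kappa$.
\end{itemize}
The first two come from hyperbolicity. For the third, translate a fixed pair of distinct boundary points by a mapping class that brings $o$ close to $x$, and take for $b(x)$ the one whose Gromov product with $x$ is larger.

\begin{theorem}\label{thm:boundary}
We have $\dim\partial Y\leq k(Y)-1$.
\end{theorem}

\begin{proof}
Let $j\geq k(Y)$, and let $Z$ be a closed subset of $\partial Y$. By \eqref{eq:lower} and Alexandroff's theorem, it suffices to prove that $\check H^j(\partial Y,Z;\Z)=0$. Represent a class in this group by a cochain $\varphi$, as in Section \ref{sec:dim}.

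Call a subset of $\partial Y$ \emph{good} if $\delta\varphi$ vanishes on it and, in case it meets $Z$, so does $\varphi$. Subsets of good sets are good, and every point has a good neighborhood. Let $h(\lambda)$ be the least integer $t\geq0$ such that $U(\lambda,t)$ is good. We claim that
\begin{equation}\label{eq:h}
(\lambda|\mu)\geq h(\lambda)+\kappa\quad\Longrightarrow\quad|h(\lambda)-h(\mu)|\leq\kappa.
\end{equation}
Indeed, $U(\mu,h(\lambda)+\kappa)$ is then contained in $U(\lambda,h(\lambda))$, so that $h(\mu)\leq h(\lambda)+\kappa$. If $h(\mu)\leq h(\lambda)$, the same argument applies with $\lambda$ and $\mu$ exchanged.

Set $R=9\kappa$, let $R'$ be given by Lemma \ref{lem:coarse} in degree $j+1$, and set $L=4R'$. Call a vertex $x$ \emph{deep} if $|x|\geq h(b(x))+L$. Let $\psi$ be the cochain on $Y$ that is equal to $b^*\varphi$ on the simplices whose vertices are all deep, and to zero on the others. Apply Lemma \ref{lem:coarse} to $z=\delta\psi$, and set
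\[
y=\psi-w.
\]
This is a $j$-cocycle on $Y$. We establish two of its properties.

\medskip
\noindent(a) \emph{If $(x|\lambda)\geq|x|-2\kappa$ for some $\lambda\in Z$, then $y$ vanishes on $B(x,R)$.}

First let $x$ be any vertex such that $B(x,R')$ contains a deep vertex $x'$. For every $x''$ in this ball,
\[
(b(x')|b(x''))\geq|x'|-2R'-3\kappa\geq h(b(x')).
\]
Hence $b$ sends $B(x,R')$ into the good set $U(b(x'),h(b(x')))$. Under the hypothesis of (a), this good set also contains $\lambda$, because $(b(x')|\lambda)\geq|x'|-R'-4\kappa$. In this case $\psi$ vanishes on $B(x,R')$. The same is obviously true if the ball contains no deep vertex. It follows that $z$ vanishes on $B(x,R')$, and that $w$ and $y$ vanish on $B(x,R)$.

\medskip
\noindent(b) \emph{If $x=\mu_t$, where $\mu\in\partial Y$ and $t=h(\mu)+2L$, then $y=b^*\varphi$ on $B(x,R)$.}

For every $x'$ in $B(x,R')$, we have $(b(x')|\mu)\geq t-R'-3\kappa\geq h(\mu)+\kappa$. By \eqref{eq:h}, $h(b(x'))\leq h(\mu)+\kappa$. Since $|x'|\geq t-R'$, the vertex $x'$ is deep. So $\psi=b^*\varphi$ on $B(x,R')$ and, as we saw in (a), $b$ sends this ball into a good set. Therefore $z$ vanishes on $B(x,R')$, and $w$ vanishes on $B(x,R)$.

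\medskip
We now pull $y$ back to the boundary. For $i=0,1,2,\ldots,\infty$, define $q_i:\partial Y\to Y$ by
\[
q_i(\mu)=\mu_t,\qquad\text{where }t=\min\{i,h(\mu)+2L\}.
\]
Consider the neighborhood $V_\lambda=U(\lambda,h(\lambda)+3L)$ of a point $\lambda$. By \eqref{eq:h}, $h$ varies by at most $2\kappa$ on $V_\lambda$. If $\mu,\mu'\in V_\lambda$ and $t,t'\leq h(\lambda)+2L+\kappa$, then $(\mu_t|\mu'_{t'})\geq\min\{t,t'\}-3\kappa$, so the distance between $\mu_t$ and $\mu'_{t'}$ is at most $|t-t'|+6\kappa$. It follows that $q_i(V_\lambda)\cup q_{i+1}(V_\lambda)$ has diameter at most $R$ for all $i$, and so does $q_\infty(V_\lambda)$.

Order the points of $\partial Y$, and let $P_i$ be the usual prism operator between the simplicial maps $q_i$ and $q_{i+1}$. It kills the simplices on which these maps agree, so the sum $\theta_1=\sum_iy\circ P_i$ is finite on each simplex. As $y$ is a cocycle and $q_0$ is constant,
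\[
q_\infty^*y=\delta\theta_1.
\]
If $\lambda\in Z$, then each vertex $x$ of $q_i(V_\lambda)$ satisfies $(x|\lambda)\geq|x|-2\kappa$. By (a), $\theta_1$ vanishes on $V_\lambda$.

Finally, (b) shows that $q_\infty^*y=(b\circ q_\infty)^*\varphi$ on every $V_\lambda$. Both $V_\lambda$ and its image under $b\circ q_\infty$ lie in the good set $U(\lambda,h(\lambda))$. Let $P$ be the prism operator from $b\circ q_\infty$ to the identity, and set $\theta_2=\varphi\circ P$. On every $V_\lambda$ we then have
\[
\varphi-(b\circ q_\infty)^*\varphi=\delta\theta_2,
\]
and $\theta_2$ vanishes on $V_\lambda$ when $\lambda\in Z$. Altogether, $\varphi=\delta(\theta_1+\theta_2)$ near each point of $\partial Y$, and $\theta_1+\theta_2$ vanishes near each point of $Z$. The class of $\varphi$ is therefore zero.
\end{proof}

The results stated in the introduction now follow.

\begin{proof}[Proof of Theorems \ref{thm:low}, \ref{thm:high}, and \ref{thm:arc}]
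Theorem \ref{thm:boundary} and Proposition \ref{prop:mirror} give Theorem \ref{thm:high}. Theorem \ref{thm:boundary} and Proposition \ref{prop:punctures} give the second statement of Theorem \ref{thm:arc}.

For the exact values, note that $k(Y)\leq3g+p-3$ in each of the cases at hand. When $g\leq1$, this is the cohomological dimension of $\Gamma$. When $g=2$, it is Proposition \ref{prop:punctures}. When $g=3$ and $Y=\C(S)$, it is Proposition \ref{prop:mirror}. Hence $\dim\partial Y\leq3g+p-4$, and \eqref{eq:lower} provides the opposite inequality.
\end{proof}

In light of Theorem \ref{thm:low}, it is natural to expect that Gabai's lower bound is always sharp.

\begin{conjecture}
For every $g$ and $p$ with $3g+p\geq5$, we have $\dim\EL(S)=3g+p-4$.
\end{conjecture}

\begin{remark}
By Theorem \ref{thm:boundary}, it would suffice to prove that $k(\C(S))\leq3g+p-3$. Our argument only uses the symmetry of the generators of $\St$. Going further seems to require a comparable understanding of the relations between them. The first open case is the closed surface of genus $4$, whose ending lamination space has dimension $8$ or $9$.
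\end{remark}

\end{document}
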